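# An optimal-transport Morawetz estimate and scattering for the energy-critical NLS without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a translation-invariant Morawetz estimate that bounds $\iint|u|^{p+1+2/d}\,dx\,dt$ for the defocusing Schrödinger equation in every dimension. Its weight solves a Monge–Ampère equation driven by $|u|^2$. We use it to remove the radial hypothesis from two results on the energy-critical equation. First, the Wiener randomization of any $f\in H^s(\mathbb R^4)$, $s>7/9$, almost surely gives a global scattering solution. Second, for all $d\ge3$, every solution of energy $E$ has scattering norm at most $C\exp(CE^C)$.

## 1. Introduction

We consider
$$i\partial_tu+\Delta u=|u|^{p-1}u\ \text{ on }\mathbb R^d,\qquad E(u)=\int\tfrac12|\nabla u|^2+\tfrac1{p+1}|u|^{p+1}\,dx.\tag{1.1}$$
The equation is energy-critical when $d\ge3$ and $p=\frac{d+2}{d-2}$.

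### Previous results

**Random data.** Let $d=4$ and $p=3$. Fix an even, nonnegative $\psi\in C_c^\infty(\mathbb R^4)$ with $\sum_{k\in\mathbb Z^4}\psi(\xi-k)=1$, and independent standard complex Gaussians $g_k$. The Wiener randomization of $f$ is
$$f^\omega=\sum_kg_k\,\psi(D-k)f.$$

Killip, Murphy and Visan [KMV] proved almost sure scattering for *radial* $f\in H^s$ with $s>5/6$. Dodson, Lührmann and Mendelson [DLM] extended this to radial $f$ with $s>1/2$. For general large $f\in H^s$ with $s<1$, even almost sure global existence was, to our knowledge, known only under an unproved a priori energy bound [BOP, DLM]. In dimensions five and six, global existence without scattering is proved in [OOP].

The known nonradial scattering theorems change the randomization so that the free evolution gains derivatives. Spitz [Sp] also randomizes in angle and in physical space, and reaches $s>5/7$. Shen, Soffer and Wu [SSW] use frequency cubes of side $|\xi|^{-a}$ with $a>10$, and reach every $s$. The Wiener randomization gives no such gain in Strichartz norms, as a lacunary sum of Galilean boosts of one bump shows.

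**Spacetime bounds.** Scattering for finite-energy data is due to Bourgain [B] in the radial case for $d=3,4$. The general case is due to Colliander, Keel, Staffilani, Takaoka and Tao [CKSTT2], Ryckman and Visan [RV], and Visan [V]. These proofs use induction on energy and give bounds of tower type or worse. Tao [T] obtained a single exponential bound for *radial* solutions.

**The common obstacle.** The Lin–Strauss estimate [LS] only penalizes concentration near a fixed point. The interaction Morawetz estimate [CKSTT1] is translation invariant. But for a solution concentrated at length scale $1/N(t)$ it controls only $\int N(t)^{-1}dt$, so it weakens as the solution concentrates. Tao points out this obstruction in [T, §2]. The estimate below is translation invariant and controls $\int N(t)^{(d-2)/d}\,dt$.

### New results

Put
$$\rho=|u|^2,\quad j=2\operatorname{Im}(\bar u\nabla u),\quad S=4\operatorname{Re}(\nabla\bar u\otimes\nabla u),\quad \Pi=\tfrac{2(p-1)}{p+1}|u|^{p+1}.$$
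The local conservation laws of mass and momentum are
$$\partial_t\rho+\operatorname{div}j=0,\qquad \partial_tj+\operatorname{div}\big(S-D^2\rho+\Pi\,\mathrm{Id}\big)=0.\tag{1.2}$$
They hold in distributions for the usual strong $H^1$ solutions when $p$ is at most energy-critical, and for sufficiently regular solutions for every $p$.

**Theorem 1.** *Let $d\ge1$, $p>1$, and let $I$ be a compact interval. Let $u\in C(I;H^1\cap L^{p+1})$ be a solution of (1.1) satisfying (1.2). Set*
$$\mathcal J=\int_I\int_{\mathbb R^d}|u|^{p+1+\frac2d}\,dx\,dt,\qquad E=\sup_IE(u(t)).$$
*With constants depending only on $d$ and $p$:*

(a) $\mathcal J\lesssim\|u\|_{L^\infty_tL^2_x}^{1+2/d}\,\|\nabla u\|_{L^\infty_tL^2_x}$;

(b) $\mathcal J\lesssim\|u\|_{L^\infty_tL^2_x}^{2/d}\,\|u\|^2_{L^\infty_tB^{1/2}_{2,1}}$;

(c) $\mathcal J\lesssim E^{1+\frac1d}\,|I|^{\frac12+\frac1d}$ *if $d\ge3$.*

**Theorem 2.** *Let $d=4$, $p=3$, $\frac79<s<1$, and let $f\in H^s(\mathbb R^4)$ be arbitrary. Almost surely, the solution of (1.1) with $u(0)=f^\omega$ is global, $u-e^{it\Delta}f^\omega\in C(\mathbb R;H^1)$, and there are $u_\pm\in H^1$ with*
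$$\lim_{t\to\pm\infty}\big\|u(t)-e^{it\Delta}(f^\omega+u_\pm)\big\|_{H^1}=0.$$

Uniqueness is meant as in Proposition 3.1 below. Theorem 2 removes the symmetry assumption from [KMV] and widens its range. We do not claim that $7/9$ is optimal, and for radial $f$ the range in [DLM] remains larger.

**Theorem 3.** *Let $d\ge3$ and $p=\frac{d+2}{d-2}$. Every $u_0\in\dot H^1(\mathbb R^d)$ with $E(u_0)\le E$ generates a global solution with*
$$\|u\|_{L^{2(d+2)/(d-2)}_{t,x}(\mathbb R\times\mathbb R^d)}\le C\exp(CE^C),\qquad C=C(d).$$

The proof does not use [CKSTT2, RV, V]. It therefore also gives a proof of their theorems with no induction on energy and no concentration compactness.

### Sources of the method

For $d=1$, estimate (a) is known from [CGT, PV]. For $d\ge2$, it is the analogue of Serre's bound on $\iint\rho^{1/d}\Pi$ for compressible gases [Se], which also rests on optimal transport. Serre's theorem needs a positive semidefinite mass–momentum tensor, and the term $-D^2\rho$ in (1.2) destroys this positivity.

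Our main observation is that the quantum part of the stress still has a good sign after integration, provided the weight is a suitable transport potential of $\rho(t)$ itself. This is Lemma 2.2(iii). Its proof differentiates the Monge–Ampère equation twice, as in Caffarelli's contraction theorem [C2] and Kolesnikov's Sobolev estimates [Ko].

**Notation.** The letters $M,N,N'$ denote dyadic numbers $\ge1$. The smooth projection $P_{\le N}$ has symbol equal to $1$ on $|\xi|\le N$ and supported in $|\xi|\le2N$. We set $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for $N\geq2$, and $\|u\|_{B^{1/2}_{2,1}}=\sum_NN^{1/2}\|P_Nu\|_2$. For symmetric matrices, $A:B=\operatorname{tr}(AB)$. We write $L^qL^r$ for $L^q_tL^r_x$.

## 2. The Morawetz estimate

We first work on the torus $\mathbb T=\mathbb R^d/(R\mathbb Z)^d$, with a parameter $0<\tau\le R^2$.

### The weight

**Lemma 2.1.** *For each positive $\rho\in C^\infty(\mathbb T)$ there is a unique $\varphi\in C^\infty(\mathbb T)$ such that $A:=\mathrm{Id}+D^2\varphi>0$ and*
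$$\rho=w\det A,\qquad w:=\exp\Big(-\frac{\varphi+\frac12|\nabla\varphi|^2}{\tau}\Big).\tag{2.1}$$
*It satisfies $|\partial_i\varphi|\le R$. If $\rho$ is a $C^1$ function of a parameter with values in $C^\infty(\mathbb T)$, then so is $\varphi$.*

The map $x+\nabla\varphi$ is the optimal transport in one step of the Jordan–Kinderlehrer–Otto scheme for the heat equation [JKO]. We use only (2.1).

*Proof.* On each line parallel to the $i$th axis, $\partial_i\varphi$ is periodic, has mean zero, and has derivative at least $-1$. Hence $|\partial_i\varphi|\le R$.

Suppose $\varphi_1,\varphi_2$ are two solutions. At a maximum of $\varphi_1-\varphi_2$ the gradients agree and $\det A_1\le\det A_2$. Then (2.1) gives $\varphi_1\le\varphi_2$ there. Uniqueness follows by symmetry.

The linearization of $\varphi\mapsto\log(w\det A)$ is $\mathcal L-\tau^{-1}$, where
$$\mathcal Lg=A^{-1}:D^2g-\tau^{-1}\nabla\varphi\cdot\nabla g.$$
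By the maximum principle and Schauder theory, it is invertible from $C^{k+2,\alpha}$ to $C^{k,\alpha}$. The implicit function theorem gives the dependence on parameters. It also gives openness in the continuity method along $\rho^\theta$, $0\le\theta\le1$, starting from $\varphi=0$.

For closedness, evaluate (2.1) at the extrema of $\varphi$ to get $|\varphi|\le\tau\|\log\rho\|_\infty$. Thus the convex function $\frac12|x|^2+\varphi$ on $\mathbb R^d$ stays within a bounded distance of $\frac12|x|^2$, and its Hessian determinant is bounded above and below. Caffarelli's interior $C^{1,\alpha}$ estimate, applied in a large sublevel set, bounds $w$ in $C^\alpha$. His interior $C^{2,\alpha}$ estimate then applies; see [C1] and [Fi, Ch. 4]. Schauder theory gives all higher bounds. ∎

We have $\rho A^{-1}=w\operatorname{cof}A$ and $\nabla w=-\tau^{-1}wA\nabla\varphi$. The cofactor matrix of a Hessian is divergence free. Therefore $\rho\,\mathcal Lg=\operatorname{div}(\rho A^{-1}\nabla g)$, and
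$$\int\rho\,g_1\mathcal Lg_2=-\int\rho\,A^{-1}\nabla g_1\cdot\nabla g_2.\tag{2.2}$$
Differentiating the logarithm of (2.1) in a space variable or in a parameter gives
$$(\mathcal L-\tau^{-1})\,\partial\varphi=\partial\rho/\rho.\tag{2.3}$$

**Lemma 2.2.** *The solution of (2.1) satisfies:*

(i) $\int\rho|\nabla\varphi|^2\le\tau^2\int|\nabla\rho|^2/\rho$;

(ii) $\|w\|_\infty\lesssim_{d,q}\tau^{-d/(2q)}\|\rho\|_{L^q(\mathbb T)}$ *for $1\le q<\infty$;*

(iii) $-\int\rho\,A:D^2\log\rho\ge0$.

*Proof.* (i) Multiply (2.3) for $\partial_i$ by $\rho\,\partial_i\varphi$, integrate, and sum over $i$. By (2.2),
$$\tau^{-1}\int\rho|\nabla\varphi|^2\le-\int\nabla\rho\cdot\nabla\varphi.$$
Now apply Cauchy–Schwarz.

(ii) Note that $\mathcal L\varphi=d-\operatorname{tr}A^{-1}-\tau^{-1}|\nabla\varphi|^2$. Taking $g_1=w^{q-1}$ and $g_2=\varphi$ in (2.2) gives
$$\int\rho w^{q-1}(d-\operatorname{tr}A^{-1})=\frac q\tau\int\rho w^{q-1}|\nabla\varphi|^2\ge0.\tag{2.4}$$
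Pointwise,
$$(q-1)(d-\operatorname{tr}A^{-1})\le(q-1)\log\det A\le(\rho/w)^{q-1}-1.$$
Hence
$$\int w^q\det A=\int\rho w^{q-1}\le\int\rho^q.$$

The map $y(x)=x+\nabla\varphi(x)$ is a diffeomorphism of $\mathbb R^d$ that commutes with lattice translations. The convex function $x'\mapsto\varphi(x')+\frac12|x'-y(x)|^2$ attains its minimum at $x'=x$, where it equals $-\tau\log w(x)$. Let $x_0$ be a minimum point of $\varphi$, so that $\|w\|_\infty=e^{-\varphi(x_0)/\tau}$. Taking $x'=x_0$ gives
$$w(x)\ge\|w\|_\infty\,e^{-|y(x)-x_0|^2/(2\tau)}.$$
Change variables to $y$ and use $\tau\le R^2$. This yields $\int w^q\det A\gtrsim\tau^{d/2}\|w\|_\infty^q$, which proves (ii).

(iii) Differentiating (2.3) once more gives
$$-\partial_i\partial_k\log\rho=-\mathcal LA_{ik}+G_{ik}+\tau^{-1}(A^2-A)_{ik},\qquad G_{ik}=\operatorname{tr}\big(A^{-1}\partial_iA\,A^{-1}\partial_kA\big).$$
Multiply by $\rho A_{ik}$, sum, and integrate. The first term is nonnegative by (2.2). The matrix $G$ is the Gram matrix of the symmetric matrices $A^{-1/2}(\partial_iA)A^{-1/2}$, so $A:G\ge0$. Finally, for $\lambda>0$,
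$$\lambda^3-\lambda^2-(1-\lambda^{-1})=\lambda^{-1}(\lambda-1)(\lambda^3-1)\ge0.$$
Thus $\int\rho\operatorname{tr}(A^3-A^2)\ge\int\rho(d-\operatorname{tr}A^{-1})\ge0$, by (2.4) with $q=1$. ∎

### The monotonicity formula

**Proposition 2.3.** *Let $\rho,j\in C^1(I;C^\infty(\mathbb T))$ and $S,\Pi\in C(I;C^\infty(\mathbb T))$ satisfy (1.2), with $S$ symmetric and*
$$\rho>0,\qquad\Pi\ge0,\qquad\rho S\ge j\otimes j+\nabla\rho\otimes\nabla\rho.\tag{2.5}$$
*Let $\varphi(t)$ solve (2.1) for $\rho(t)$, and set $\mathcal M(t)=\int\nabla\varphi\cdot j$. Then*
$$\mathcal M'(t)\ge d\int\Pi\,(\rho/w)^{1/d}-\int(\operatorname{tr}S+d\,\Pi).$$

*Proof.* Put $\mathcal D=-\int j\cdot\nabla\partial_t\varphi=-\int\partial_t\rho\,\partial_t\varphi$. By (2.3) and (2.2),
$$\mathcal D=\int\rho\,A^{-1}\nabla\partial_t\varphi\cdot\nabla\partial_t\varphi+\tau^{-1}\int\rho(\partial_t\varphi)^2.$$
Cauchy–Schwarz in the definition of $\mathcal D$ therefore gives $\mathcal D\le\mathcal D^{1/2}\big(\int Aj\cdot j/\rho\big)^{1/2}$. Hence $\mathcal D\le\int Aj\cdot j/\rho$.

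Since $D^2\varphi=A-\mathrm{Id}$, the momentum equation gives
$$\mathcal M'=-\mathcal D+\int A:(S-D^2\rho)+\int\Pi\operatorname{tr}A-\int(\operatorname{tr}S+d\,\Pi).$$
By (2.5),
$$A:(S-D^2\rho)\ge Aj\cdot j/\rho-\rho\,A:D^2\log\rho.$$
By Lemma 2.2(iii), the first two terms in $\mathcal M'$ have a nonnegative sum. Finally, $\operatorname{tr}A\ge d(\det A)^{1/d}=d(\rho/w)^{1/d}$. ∎

### Proof of Theorem 1

Assume $u\neq0$. For $g\in L^1(\mathbb R^d)$ and $\delta>0$, let
$$\langle g\rangle(x)=\sum_{n\in\mathbb Z^d}(e^{\delta\Delta}g)(x+Rn).$$
This is convolution with a smooth, positive, periodic kernel. The fields $\langle\rho\rangle,\langle j\rangle,\langle S\rangle,\langle\Pi\rangle$ satisfy the linear system (1.2) and have the regularity required in Proposition 2.3. They also satisfy (2.5), because for $e\in\mathbb R^d$,
$$(e\cdot\nabla\langle\rho\rangle)^2+(e\cdot\langle j\rangle)^2=|\langle2\bar u\,e\cdot\nabla u\rangle|^2\le\langle\rho\rangle\,\langle S\rangle e\cdot e.$$
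Apply Proposition 2.3 to these fields and integrate in time:
$$\int_I\int_{\mathbb R^d}(e^{\delta\Delta}\Pi)(e^{\delta\Delta}\rho)^{1/d}\lesssim\sup_I\|w\|_\infty^{1/d}\Big(\sup_I|\mathcal M|+|I|E\Big).\tag{2.6}$$
By Fatou's lemma, the lower limit of the left side as $\delta\to0$ controls $\mathcal J$. We bound the right side uniformly in $\delta$ and then let $R\to\infty$.

(a) Take $\tau=R^2$. Lemma 2.2(ii) with $q=1$ gives $\|w\|_\infty^{1/d}\lesssim R^{-1}\|u\|_2^{2/d}$. Also $|\mathcal M|\lesssim R\|u\|_2\|\nabla u\|_2$. The contribution of $|I|E$ vanishes in the limit.

(b) Keep $\tau=R^2$, with $R\ge1$. We have
$$\mathcal M=2R\sum_i\operatorname{Im}\int_{\mathbb R^d}b_i\,\bar u\,\partial_iu,\qquad b_i=R^{-1}e^{\delta\Delta}\partial_i\varphi.$$
Each $b_i$ is periodic, with $|b_i|\le1$ and $\partial_ib_i\ge-1/R$. So $|\partial_ib_i|$ has integral at most $2$ on every segment of length $R$ parallel to the $i$th axis. On such a segment, $\sup|g|^2\le\int(|g|^2+2|g||\partial_ig|)$. Therefore
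$$\int_{\mathbb R^d}|\partial_ib_i|\,|g|^2\lesssim\|g\|_2\|g\|_{H^1}.$$
It follows that
$$\Big|\int b_i\,\overline{P_Mu}\,\partial_iP_Nu\Big|\lesssim(MN)^{1/2}\|P_Mu\|_2\|P_Nu\|_2.$$
This is immediate for $N\le M$, and follows after an integration by parts for $N>M$. Summing gives $|\mathcal M|\lesssim R\|u\|^2_{B^{1/2}_{2,1}}$.

(c) Take $\tau=|I|$ and $q=\frac d{d-2}$. Sobolev's inequality on cubes of side $R$ gives
$$\|\langle\rho\rangle\|_{L^q(\mathbb T)}\lesssim\|\nabla u\|_2^2+R^{-2}\|u\|_2^2.$$
Hence $\|w\|_\infty\lesssim|I|^{-(d-2)/2}E$ for large $R$. Cauchy–Schwarz, Lemma 2.2(i) and (2.5) give $|\mathcal M|\le\tau\int\operatorname{tr}\langle S\rangle\lesssim|I|E$. Insert both bounds into (2.6). ∎

## 3. Almost sure scattering

In this section $d=4$ and $\mathcal N(u)=|u|^2u$. Fix $\frac79<\sigma<s<1$. Besides the usual Strichartz estimates [KT], we use two known results.

**Proposition 3.1** ([DLM, Theorems 1.3 and 1.8]). *Let $f\in H^s(\mathbb R^4)$ with $\frac13<s<1$. Almost surely there is a unique maximal solution $u=e^{it\Delta}f^\omega+v$ on an open interval $I_*\ni0$, with $v(0)=0$ and $v\in C(I;\dot H^1)\cap X(I)$ for all compact $I\subset I_*$. If $\sup_{I_*}\|\nabla v\|_2<\infty$, then $I_*=\mathbb R$ and $e^{-it\Delta}v(t)$ converges in $\dot H^1$ as $t\to\pm\infty$.*

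Here $X(I)$ is the solution space of [DLM]. We need only that it controls the Strichartz norm $\|\nabla v\|_{L^3_{t,x}}$.

The second result is the inhomogeneous estimate
$$\Big\|\int_0^te^{i(t-t')\Delta}H(t')\,dt'\Big\|_{L^{q_1}L^{r_1}}\lesssim\|H\|_{L^{3/2}_{t,x}},\qquad\frac1{q_1}+\frac2{r_1}=1,\quad4\le r_1<6.\tag{3.1}$$
It is the non-sharp case of Foschi's theorem [Fo, Theorem 1.4], with dual pair $(3,3)$. Note that it allows $q_1<2$.

### Estimates for the free evolution

For a function $z$ on $I\times\mathbb R^4$, put
$$\mathcal B(z)=\|z\|_{L^\infty L^2}^2+\|\bar z\,(i\partial_t+\Delta)z\|_{L^1_{t,x}}.$$
Let $F_N=e^{it\Delta}P_Nf^\omega$, and let $\Phi_N$ denote either $F_N$ or $N^{-2}\Delta F_N$.

**Lemma 3.2.** *There is a dyadic constant $0<c\le\frac1{16}$ and, almost surely, a finite $K$ such that the following hold for all $N$. First,*
$$\|\Phi_N\|_{L^qL^r(\mathbb R\times\mathbb R^4)}\le KN^{-\sigma}\qquad\text{for }2\le q,r\le\infty,\ \ \tfrac1q+\tfrac2r\le1.\tag{3.2}$$
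*Second, let $I$ be compact and let $z\in C^1(I;L^2)$ have Fourier support in $|\xi|\le2M$, where $1\le M\le cN$. Then*
$$\|\Phi_Nz\|_{L^2_{t,x}(I\times\mathbb R^4)}\le KN^{-\sigma-\frac12}\mathcal B(z)^{1/2}.\tag{3.3}$$

The function $z$ is allowed to depend on $\omega$.

*Proof.* Write $\Phi_N=\sum_kg_kh_k$. Each $h_k$ is a deterministic free wave with frequencies within $O(1)$ of $k$, and $\sum_k\|h_k(0)\|_2^2\lesssim N^{-2s}$. Let $W=(\sum_k|h_k|^2)^{1/2}$. The Minkowski, unit-scale Bernstein and Strichartz inequalities give $\|W\|_{L^qL^r}\lesssim N^{-s}$ for the exponents in (3.2).

At each point, $\Phi_N$ has the law of $Wg_0$. Set $\Psi_N=|\Phi_N|\mathbf 1_{\{|\Phi_N|>N^{s-\sigma}W\}}$. Minkowski's inequality and the Gaussian tail bound give, for finite $q,r$,
$$\mathbb E\|\Phi_N\|_{L^qL^r}\lesssim N^{-s},\qquad\mathbb E\|\Psi_N\|_{L^2L^4}\lesssim N^{-10}.$$
The first bound is also clear for $(q,r)=(\infty,2)$. Bernstein's inequality in space and time extends it to $(2,\infty)$ and $(\infty,\infty)$, with a loss $N^\varepsilon$. Summing expectations in $N$ gives (3.2) almost surely for these three pairs and for $(2,4)$. Interpolation gives the remaining pairs. In the same way, $\|\Psi_N\|_{L^2L^4}\lesssim_\omega N^{-3}$.

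Now $|\Phi_N|\le N^{s-\sigma}W+\Psi_N$, and $\|z\|_{L^\infty L^4}\lesssim N\|z\|_{L^\infty L^2}$. So (3.3) follows from the deterministic bound
$$\|h_kz\|^2_{L^2_{t,x}}\lesssim N^{-1}\|h_k(0)\|_2^2\,\mathcal B(z).\tag{3.4}$$
We prove it by an interaction argument in the spirit of [PV].

If $h_k\ne0$ and $c$ is small, then $|k|\ge N/4$. Rotate so that $k=|k|e_1$, and write $h_k=e^{ik\cdot x}h$ and $x=(x_1,x')$. Set
$$\mu=\int|h|^2dx',\qquad\nu=\int|z|^2dx',\qquad J_g=2\operatorname{Im}\int\bar g\,\partial_1g\,dx'.$$
Bernstein's inequality in $x'$ gives
$$\|h_kz\|_{L^2_{t,x}}^2\lesssim\Lambda:=\sup_{a\in\mathbb R}\int_I\int\mu(t,x_1+a)\,\nu(t,x_1)\,dx_1dt<\infty.$$
The densities satisfy
$$\partial_t\mu+\partial_1(2|k|\mu+J_h)=0,\qquad\partial_t\nu+\partial_1J_z=2\operatorname{Im}\int\bar z\,(i\partial_t+\Delta)z\,dx'.$$
Differentiate $\iint_{x_1>y_1}\mu(t,x_1)\nu(t,y_1)$ in time and integrate over $I$. This gives
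$$2|k|\iint\mu\nu\le C\|h_k(0)\|_2^2\,\mathcal B(z)+\iint\big(|J_h|\nu+\mu|J_z|\big).$$

We can write $\partial_1z=\kappa*z$, a convolution in $x_1$ with $\|\kappa\|_1\lesssim M$. Hence $|J_z|\le\|\kappa\|_1\nu+|\kappa|*\nu$, and $\iint\mu|J_z|\lesssim M\Lambda$. Likewise $\iint|J_h|\nu\lesssim\Lambda$. The same bounds hold for every translate of $h_k$, so
$$2|k|\Lambda\le C\|h_k(0)\|_2^2\,\mathcal B(z)+CM\Lambda.$$
For small $c$ we absorb the last term and obtain (3.4). ∎

### The energy bound

Fix $\omega$ for which Proposition 3.1 and Lemma 3.2 hold. For dyadic $n$, let $F^{(n)}=\sum_{N\le n}F_N$, and let $u^{(n)}$ be the solution with data $F^{(n)}(0)$. By [RV] (or Theorem 3) and persistence of regularity, it is global and lies in $C(\mathbb R;H^k)$ for all $k$.

**Proposition 3.3.** *With norms over $\mathbb R\times\mathbb R^4$,*
$$\sup_n\Big(\|u^{(n)}-F^{(n)}\|_{L^\infty H^1}+\|u^{(n)}\|_{L^{9/2}_{t,x}}\Big)<\infty.$$

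*Proof.* Drop the superscript $n$, set $F_N=0$ for $N>n$, and write $u=F+v$. We work on a compact interval $I\ni0$. Constants may depend on $K$, but not on $n$ or $I$. Mass conservation gives $\|u\|_2+\|v\|_2\lesssim1$. Define
$$Y=1+\|\nabla v\|_{L^\infty L^2},\qquad m_M=Y/M+M^{-\sigma},\qquad u_M=F_M+P_Mv.$$
Then $u=\sum_Mu_M$ and $(i\partial_t+\Delta)u_M=P_M\mathcal N(u)$. Also $\|u_M\|_{L^\infty L^2}\lesssim\min(1,m_M)$. We write $u_{\le M}$ and $u_{>M}$ for the partial sums. Below, $\varepsilon>0$ is arbitrarily small and may change from line to line.

**Step 1: spacetime bounds.** Since $\sigma>\frac12$,
$$\|u(t)\|_{B^{1/2}_{2,1}}\lesssim\sum_MM^{1/2}\big(\min(1,Y/M)+M^{-\sigma}\big)\lesssim Y^{1/2}.$$
Theorem 1(b) therefore gives
$$\|u\|_{L^{9/2}_{t,x}}^{9/2}\lesssim Y.\tag{3.5}$$
In particular $\|\mathcal N(u)\|_{L^{3/2}_{t,x}}\lesssim Y^{2/3}$. Using (3.1) and (3.2), we obtain
$$\|P_Mv\|_{L^\infty L^2}\lesssim m_M,\qquad\|P_Mv\|_{L^{q_1}L^{r_1}}\lesssim Y^{2/3},\qquad\|P_Mv\|_{L^{9/2}_{t,x}}\lesssim Y^{2/9}.$$
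We interpolate these with weights $\alpha$, $\beta$ and $1-\alpha-\beta$. At the limiting pair $(q_1,r_1)=(\frac32,6)$, the weights below would give the bound $m_M^\alpha Y^{1/q}$ in $L^qL^r$.

| $(q,r)$ | $(2,4)$ | $(2,\frac{16}3)$ | $(4,\frac{32}9)$ | $(4,4)$ | $(4,\frac{32}7)$ |
|---|---|---|---|---|---|
| $\alpha$ | $1/4$ | $0$ | $1/4$ | $1/8$ | $0$ |
| $\beta$ | $3/4$ | $5/8$ | $3/16$ | $1/8$ | $1/16$ |

Take $r_1<6$ close to $6$. A small change of the weights then gives the same $q$, and a spatial exponent that is at most $r$ and arbitrarily close to it. Apply Bernstein's inequality and use $M^{-1}\le m_M\le2Y$. Together with (3.2), this gives, for each column,
$$\|P_Mv\|_{L^qL^r}+\|u_M\|_{L^qL^r}\lesssim(MY)^\varepsilon\,m_M^\alpha\,Y^{1/q}.\tag{3.6}$$
By geometric summation, (3.6) also holds for $P_{>M}v$ and $u_{>M}$ when $\alpha>0$, and for $u_{\le M}$ when $\alpha=0$. The second column and Bernstein's inequality give
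$$\|u_M\|_{L^2L^6}+\|u_{\le M}\|_{L^2L^6}\lesssim(MY)^\varepsilon M^{1/12}Y^{1/2}.\tag{3.7}$$

**Step 2: the size of $\mathcal B(u_M)$.** Put $u_-=u_{\le M/16}$, which is zero if $M<16$, and $u_+=u-u_-$. Then $P_M\mathcal N(u_-)=0$, and
$$|\mathcal N(u)-\mathcal N(u_-)|\lesssim|u_+|^3+|u_+||u_-|^2.$$
The Hölder and Young inequalities give
$$\|u_MP_M\mathcal N(u)\|_{L^1_{t,x}}\lesssim\|u_M\|_{L^4_{t,x}}\|u_+\|^3_{L^4_{t,x}}+\|u_M\|_{L^4L^{32/9}}\|u_+\|_{L^4L^{32/9}}\|u_-\|^2_{L^4L^{32/7}}.$$
By (3.6),
$$\mathcal B(u_M)\lesssim(MY)^\varepsilon\,Y\,m_M^{1/2}.\tag{3.8}$$

**Step 3: the energy identity.** Both $E(u)$ and $\|\nabla F\|_2$ are conserved, and $v(0)=0$. Hence
$$\tfrac12\|\nabla v(t)\|_2^2+\tfrac14\|u(t)\|_4^4=\tfrac14\|F(0)\|_4^4-\operatorname{Re}\int\nabla v(t)\cdot\nabla\overline{F(t)}\,dx.$$
It follows that
$$Y^2\lesssim1+\sum_N\Gamma_N,\qquad\Gamma_N=\sup_I\Big|\int\nabla v\cdot\nabla\overline{F_N}\,dx\Big|.$$
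Clearly $\Gamma_N\lesssim N^{1-\sigma}Y$. Define $N_0$ by $N_0^{1-\sigma}=\eta Y$, where $\eta$ is a small constant depending on $K$. The terms with $N\le N_0$ can then be absorbed, leaving
$$Y^2\lesssim1+\sum_{N>N_0}\Gamma_N.\tag{3.9}$$
We may assume $N_0\ge1/c$, since otherwise $Y\lesssim1$.

**Step 4: high frequencies.** Let $N>N_0$, so that $Y\lesssim N^{1-\sigma}$. Then
$$Mm_M\lesssim N^{1-\sigma}\quad(M\le N),\qquad m_M\lesssim M^{-\sigma}\quad(M\gtrsim N).$$
Write $u=\ell+F^h+v^h$, where
$$\ell=u_{\le cN},\qquad F^h=\sum_{N'>cN}F_{N'},\qquad v^h=P_{>cN}v.$$
Put $\Phi=N^{-2}\Delta F_N$. The Fourier supports of $\mathcal N(\ell)$ and $\Phi$ are disjoint. Duhamel's formula therefore gives
$$\Gamma_N\lesssim N^2\int_I\int|\Phi|\Big(|F^h|^3+|v^h|^3+|F^h||\ell|^2+|v^h||\ell|^2\Big)=:T_1+T_2+T_3+T_4.$$

By (3.2), $T_1\lesssim N^{2-4\sigma}$. By (3.2) and the first column of (3.6),
$$T_2\le N^2\|\Phi\|_{L^\infty_{t,x}}\|v^h\|_{L^\infty L^2}\|v^h\|_{L^2L^4}^2\lesssim N^{1-\frac32\sigma+\varepsilon}Y^2.$$

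For $T_3$, let $M\le cN<N'$. We claim that
$$\|\Phi_{N'}u_M\|_{L^2_{t,x}}\lesssim N^\varepsilon(N')^{-\sigma-\frac12}Y.$$
If $M\le cN'$, this follows from (3.3) and (3.8). Otherwise $M\sim N'\sim N$, and $\|\Phi_{N'}\|_{L^2L^\infty}\|u_M\|_{L^\infty L^2}\lesssim N^{-2\sigma}$. Summing in $M$ and $N'$,
$$T_3\le N^2\|\Phi\ell\|_{L^2_{t,x}}\|F^h\ell\|_{L^2_{t,x}}\lesssim N^{1-2\sigma+\varepsilon}Y^2.$$

Finally, $T_4\lesssim NY\|\Phi\ell^2\|_{L^1L^2}$, and $\ell^2=\sum_{M\le cN}u_M(2u_{\le M}-u_M)$. By Hölder's inequality, (3.2), (3.3), (3.7) and (3.8),
$$\begin{aligned}
\|\Phi u_M(2u_{\le M}-u_M)\|_{L^1L^2}&\le\|\Phi u_M\|_{L^2_{t,x}}^{1/2}\,\|\Phi u_M\|_{L^2L^6}^{1/2}\,\|2u_{\le M}-u_M\|_{L^2L^6}\\
&\lesssim N^{-\sigma-\frac14+\varepsilon}\big(Ym_M^{1/2}\big)^{1/4}\big(M^{1/12}Y^{1/2}\big)^{3/2}\\
&=N^{-\sigma-\frac14+\varepsilon}\,Y\,(Mm_M)^{1/8}.
\end{aligned}$$
Summing in $M$ gives
$$T_4\lesssim N^{\frac98(1-\sigma)-\frac14+\varepsilon}Y^2.$$

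Since $\sigma>\frac79$, all four exponents of $N$ are negative for small $\varepsilon$. Thus $\Gamma_N\lesssim N^{-\delta}Y^2$ for some $\delta>0$. By (3.9),
$$Y^2\lesssim1+Y^{2-\delta/(1-\sigma)}.$$
As $Y$ is finite, $Y\lesssim1$ uniformly in $n$ and $I$. The $L^{9/2}$ bound now follows from (3.5). ∎

### Proof of Theorem 2

Let $F=e^{it\Delta}f^\omega$, and let $u=F+v$ be the solution from Proposition 3.1. Fix $[0,T]\subset I_*$; negative times are treated in the same way. We show that $u^{(n)}\to u$ on $[0,T]$ in the norm
$$\|z\|_Z=\big\||\nabla|^{1/2}z\big\|_{L^8L^{16/5}}.$$
By (3.2), $F\in Z$ and $F^{(n)}\to F$ in $Z$. Interpolation gives $\nabla v\in L^8L^{16/7}$, so $v\in Z([0,T])$ by Sobolev embedding.

The fractional Leibniz rule and the embedding $\dot W^{1/2,16/5}\subset L^{16/3}$ give
$$\|z_1\bar z_2z_3\|_{\dot W^{1/2,16/11}}\lesssim\prod_i\|z_i\|_{\dot W^{1/2,16/5}}.$$
The propagator maps $L^{16/11}$ to $L^{16/5}$ with norm $O(|t|^{-3/4})$. Convolution with $|t|^{-3/4}$ maps $L^{8/3}_t$ to $L^8_t$.

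Split $[0,T]$ into finitely many intervals $[t_i,t_{i+1}]$ on which $\|u\|_Z\le\eta_0$, for a small absolute constant $\eta_0$. Put $e_n(t)=\|u^{(n)}-u\|_{Z([0,t])}$. For $t\in[t_i,t_{i+1}]$, Duhamel's formula and the bounds above give
$$e_n(t)\le\|F^{(n)}-F\|_Z+C\|u\|^2_{Z([0,T])}e_n(t_i)+C\eta_0^2e_n(t)+Ce_n(t)^3.$$
Continuity in $t$ and induction on $i$ show that $e_n(T)\to0$.

The bounds of Proposition 3.3 therefore pass to the limit: $v\in L^\infty(I_*;H^1)$ and $u\in L^{9/2}(I_*\times\mathbb R^4)$. By Proposition 3.1, $u$ is global and $e^{-it\Delta}v(t)$ converges in $\dot H^1$. Since $\mathcal N(u)\in L^{3/2}_{t,x}$, the Strichartz estimates give continuity and convergence in $L^2$ as well. ∎

## 4. The exponential bound

Let $d\ge3$, $p=\frac{d+2}{d-2}$ and $2^*=\frac{2d}{d-2}$. We may assume $E\ge1$. By the standard local theory, it suffices to prove the bound for a solution
$$u\in C_t\dot H^1\cap L^{2(d+2)/(d-2)}_{t,x}$$
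on a compact interval $I_0$.

Theorem 1(c) applies to $u$. To see this, approximate the data in $\dot H^1$ by $H^1$ functions. By the stability theory [TV], the corresponding solutions exist on $I_0$ and converge in $L^{2(d+2)/(d-2)}_{t,x}$. Then apply Fatou's lemma.

We use the following result of Tao. It does not require symmetry: as stated at the start of [T, §3], symmetry enters that paper only in the subsequent corollary, which moves the points $x_n$ to the origin.

**Proposition 4.1** ([T, Proposition 3.3 and the construction preceding it]). *There are a number $2\le K\le CE^C$ and a partition of $I_0$ into consecutive intervals $I_1,\dots,I_J$ such that*
$$\int_{I_n}\int|u|^{\frac{2(d+2)}{d-2}}\,dx\,dt\le1$$
*for all $n$, and all but at most $K$ of the intervals are good. Here $I_n$ is called good if there is $x_n\in\mathbb R^d$ with*
$$\|u(t)\|_{L^2(B(x_n,K|I_n|^{1/2}))}\ge K^{-1}|I_n|^{1/2}\qquad\text{for all }t\in I_n.\tag{4.1}$$

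It remains to show that $J\le\exp(CE^C)$. We follow the counting argument of Bourgain and Tao, with Theorem 1(c) in place of the Lin–Strauss estimate.

**Step 1: every block contains a long interval.** Call a union $\mathcal I$ of consecutive good intervals a *block*. Set $\theta=\frac12+\frac1d$, so that $\theta<1$. Hölder's inequality and (4.1) give, for good $I_n$,
$$\int_{I_n}\int|u|^{2^*+2/d}\,dx\,dt\ge K^{-C}|I_n|^\theta.$$
Theorem 1(c) then yields $\sum_{I_n\subset\mathcal I}|I_n|^\theta\le CE^C|\mathcal I|^\theta$. On the other hand,
$$|\mathcal I|\le\max_{I_n\subset\mathcal I}|I_n|^{1-\theta}\sum_{I_n\subset\mathcal I}|I_n|^\theta.$$
Hence there is $1\le K_1\le CE^C$ such that every block satisfies
$$\max_{I_n\subset\mathcal I}|I_n|\ge|\mathcal I|/K_1.\tag{4.2}$$

**Step 2: nested blocks.** For a large constant $C_0=C_0(d)$, put
$$K_2=C_0E^{1/2}KK_1,\qquad K_3=C_0E^{1/2}KK_2,\qquad H=K_1K_3^2.$$
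Let $\#\mathcal I$ denote one plus the number of intervals in $\mathcal I$. There is a block $\mathcal I_1$, possibly empty, with $\#\mathcal I_1\ge(J+1)/(K+1)$.

Given a nonempty block $\mathcal I_k$, let $\lambda_k^2$ be the length of its longest interval. Let $y_k$ be the centre that (4.1) assigns to this interval. Delete from $\mathcal I_k$ all intervals longer than $|\mathcal I_k|/H$. There are at most $H$ of them, and by (4.2) there is at least one. Among the remaining blocks, possibly empty, choose $\mathcal I_{k+1}$ with $\#\mathcal I_{k+1}\ge\#\mathcal I_k/(H+1)$.

Let $\mathcal I_{m+1}$ be the first empty block. Then
$$J\le(K+1)(H+1)^m.\tag{4.3}$$
Moreover, (4.2) gives $|\mathcal I_k|\le K_1\lambda_k^2$ for $k\le m$, and $\lambda_{k+1}\le\lambda_k/K_3$ for $k<m$.

**Step 3: each scale carries energy at a common time.** Assume $m\ge1$ and choose $t_*\in\mathcal I_m$. For any cutoff $\chi$, the first equation in (1.2) gives
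$$\big|\partial_t\|\chi u\|_2\big|\lesssim E^{1/2}\|\nabla\chi\|_\infty.$$
Take $\chi=1$ on $B(y_k,K_2\lambda_k)$, supported in $B_k=B(y_k,2K_2\lambda_k)$. Since $t_*\in\mathcal I_k$, (4.1) yields
$$\|u(t_*)\|_{L^2(B_k)}\ge\frac{\lambda_k}K-\frac{CE^{1/2}K_1\lambda_k^2}{K_2\lambda_k}\ge\frac{\lambda_k}{2K}.$$
By the Hölder and Sobolev inequalities, the smaller balls carry little mass:
$$\sum_{i>k}\|u(t_*)\|_{L^2(B_i)}\le CE^{1/2}K_2\sum_{i>k}\lambda_i\le\frac{\lambda_k}{4K}.$$
So $u(t_*)$ has $L^2$ norm at least $\lambda_k/(4K)$ on $B_k\setminus\bigcup_{i>k}B_i$. By Hölder's inequality, its $L^{2^*}$ norm on this set is $\gtrsim(KK_2)^{-1}$.

These $m$ sets are disjoint, wherever the centres lie. Since $\int|u(t_*)|^{2^*}\lesssim E$, we get
$$m\lesssim E(KK_2)^{2^*}\le CE^C.$$
By (4.3), $J\le\exp(CE^C)$. This proves Theorem 3. ∎

## References

[B] J. Bourgain, *Global wellposedness of defocusing critical nonlinear Schrödinger equation in the radial case*, J. Amer. Math. Soc. 12 (1999).

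[BOP] Á. Bényi, T. Oh, O. Pocovnicu, *On the probabilistic Cauchy theory of the cubic nonlinear Schrödinger equation on $\mathbb R^d$, $d\ge3$*, Trans. Amer. Math. Soc. Ser. B 2 (2015).

[C1] L. Caffarelli, *Interior $W^{2,p}$ estimates for solutions of the Monge–Ampère equation*, Ann. of Math. 131 (1990); *Some regularity properties of solutions of Monge Ampère equation*, Comm. Pure Appl. Math. 44 (1991).

[C2] L. Caffarelli, *Monotonicity properties of optimal transportation and the FKG and related inequalities*, Comm. Math. Phys. 214 (2000).

[CGT] J. Colliander, M. Grillakis, N. Tzirakis, *Tensor products and correlation estimates with applications to nonlinear Schrödinger equations*, Comm. Pure Appl. Math. 62 (2009).

[CKSTT1] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$*, Comm. Pure Appl. Math. 57 (2004).

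[CKSTT2] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global well-posedness and scattering for the energy-critical nonlinear Schrödinger equation in $\mathbb R^3$*, Ann. of Math. 167 (2008).

[DLM] B. Dodson, J. Lührmann, D. Mendelson, *Almost sure local well-posedness and scattering for the 4D cubic nonlinear Schrödinger equation*, Adv. Math. 347 (2019). Theorem numbers refer to arXiv:1802.03795.

[Fi] A. Figalli, *The Monge–Ampère Equation and Its Applications*, EMS, 2017.

[Fo] D. Foschi, *Inhomogeneous Strichartz estimates*, J. Hyperbolic Differ. Equ. 2 (2005).

[JKO] R. Jordan, D. Kinderlehrer, F. Otto, *The variational formulation of the Fokker–Planck equation*, SIAM J. Math. Anal. 29 (1998).

[KMV] R. Killip, J. Murphy, M. Visan, *Almost sure scattering for the energy-critical NLS with radial data below $H^1(\mathbb R^4)$*, Comm. Partial Differential Equations 44 (2019).

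[Ko] A. Kolesnikov, *On Sobolev regularity of mass transport and transportation inequalities*, Theory Probab. Appl. 57 (2013).

[KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[LS] J.-E. Lin, W. Strauss, *Decay and scattering of solutions of a nonlinear Schrödinger equation*, J. Funct. Anal. 30 (1978).

[OOP] T. Oh, M. Okamoto, O. Pocovnicu, *On the probabilistic well-posedness of the nonlinear Schrödinger equations with non-algebraic nonlinearities*, Discrete Contin. Dyn. Syst. 39 (2019).

[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[RV] E. Ryckman, M. Visan, *Global well-posedness and scattering for the defocusing energy-critical nonlinear Schrödinger equation in $\mathbb R^{1+4}$*, Amer. J. Math. 129 (2007).

[Se] D. Serre, *Divergence-free positive symmetric tensors and fluid dynamics*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018).

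[Sp] M. Spitz, *Almost sure local wellposedness and scattering for the energy-critical cubic nonlinear Schrödinger equation with supercritical data*, arXiv:2110.11051.

[SSW] J. Shen, A. Soffer, Y. Wu, *Almost sure scattering for the nonradial energy-critical NLS with arbitrary regularity in 3D and 4D cases*, arXiv:2111.11935.

[T] T. Tao, *Global well-posedness and scattering for the higher-dimensional energy-critical nonlinear Schrödinger equation for radial data*, New York J. Math. 11 (2005).

[TV] T. Tao, M. Visan, *Stability of energy-critical nonlinear Schrödinger equations in high dimensions*, Electron. J. Differential Equations 2005, No. 118.

[V] M. Visan, *The defocusing energy-critical nonlinear Schrödinger equation in higher dimensions*, Duke Math. J. 138 (2007).
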